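\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\p}{\mathfrak p}
\newcommand{\pb}{{\bar{\mathfrak p}}}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bff}{\mathbf f}
\newcommand{\bfg}{\mathbf g}
\newcommand{\Nm}{\mathrm N}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ch}{\operatorname{char}}
\newcommand{\Frob}{\mathrm{Frob}}
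\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}
\title{\textsc{The Main Conjecture for Rankin--Selberg $p$-adic $L$-functions in the Residually Reducible Case}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the three-variable Iwasawa--Greenberg main conjecture for the product of a Hida family with a CM family of higher weight, whenever $p\ge5$ and the residual representation of the Hida family is reducible over the imaginary quadratic field. The result is an integral equality of ideals, with no condition on the level, the nebentypus, the Hecke character or the root numbers. Wan had proved one divisibility in the irreducible case, under conditions on all of these. The proof combines an integrality theorem for the periods of theta series, Beilinson--Flach elements, a deformation at auxiliary primes, and Rubin's main conjecture.
\end{abstract}

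\section{Introduction}
Let $p\ge5$ be a prime. The main conjectures of Iwasawa theory predict that a $p$-adic $L$-function generates the characteristic ideal of a Selmer group. For modular forms the two divisibilities usually have different sources. Euler systems bound the Selmer group from above, as in Kato's work \cite{Kato}, and Eisenstein congruences bound it from below, as in the work of Skinner and Urban \cite{SU}. Using congruences on $\mathrm{GU}(3,1)$, Wan \cite{Wan} obtained the lower bound for the Rankin--Selberg product of a Hida family with a CM form of higher weight. He assumes, among other things, that the residual representation is irreducible. Here we prove the whole conjecture when it is reducible.

Let $K$ be an imaginary quadratic field in which $p=\p\pb$ splits, and let $\Gamma$ be the Galois group of its $\Z_p^2$-extension. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$. Let $\bff$ be a Hida family of ordinary cuspidal eigenforms, new outside $p$, whose coefficient ring $\I$ is a normal domain finite over $\cO[[W]]$. Write $\bar\rho_\bff$ for its semisimple residual representation. Let $\xi:G_K\to\cO^\times$ be a continuous character, for instance the $p$-adic avatar of a Hecke character, and let $\Sigma$ be a finite set containing all bad primes. To these data are attached a dual Selmer group $X_{\bff,\xi}$, a $p$-adic $L$-function $\cL_{\bff,\xi}$, and their $\Sigma$-imprimitive versions (Section \ref{mc}). The superscript $\ur$ denotes completed base change to the maximal unramified extension of $\cO$.

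Wan's theorem \cite[Theorem 1.1]{Wan} is the inclusion $\ch X_{\bff,\xi}\subseteq(\cL_{\bff,\xi})$. It requires $\bff$ to have square-free tame level and a weight two member with trivial character. Its remaining hypotheses are that $\xi$ lies on a self-dual branch, that $\bar\rho_\bff|_{G_K}$ is irreducible, that $\bar\rho_\bff$ is ramified at a non-split prime, that the CM form of $\xi$ is residually irreducible and $p$-distinguished, that certain local root numbers are $+1$, and that $\xi$ has split conductor. Our first theorem says that when irreducibility fails, equality holds and none of the other hypotheses is needed.

\begin{theorem}\label{T1}
Let $p\ge5$, and suppose that $\bar\rho_\bff|_{G_K}$ is reducible over $\bar{\mathbb F}_p$. Then for every $\xi$, every $\Sigma$ and every choice of Galois-stable lattice, the modules $X_{\bff,\xi}$ and $X^\Sigma_{\bff,\xi}$ are torsion, and
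$$\ch X_{\bff,\xi}=(\cL_{\bff,\xi}),\qquad \ch X^\Sigma_{\bff,\xi}=(\cL^\Sigma_{\bff,\xi})$$
as ideals of $\I^\ur[[\Gamma]]$. These ideals are non-zero modulo the maximal ideal of $\I^\ur$.
\end{theorem}

There is a two-variable statement for each member of the family.

\begin{theorem}\label{T2}
Under the same hypothesis, let $f$ be the specialization of $\bff$ at any $\bar\Q_p$-point of $\I$, classical or not. Then $X_{f,\xi}$ and $X_{f,\xi}^\Sigma$ are torsion, and their characteristic ideals in $\cO^\ur[[\Gamma]]$ are generated by $\cL_{f,\xi}$ and $\cL^\Sigma_{f,\xi}$.
\end{theorem}

These are Conjectures 2.2 and 2.3 of \cite{Wan} in the reducible case. In particular the irreducibility hypothesis (c) can be deleted from both main theorems of that paper. The theorems apply to the family through $\Delta$ at $p=691$, and to every elliptic curve with a rational $p$-isogeny and good or multiplicative reduction at $p\ge5$. In these examples $K$ is any field in which $p$ splits, and $\xi$ need not be self-dual.

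We do not prove the conjecture for a general irreducible residual representation. There the method gives the following conditional result.

\begin{theorem}\label{T3}
Let $p\ge5$ and let $f$ be an ordinary newform of weight two. Suppose that $X_{f,\xi}$ is torsion and that $\varpi$ does not divide its characteristic ideal.
\begin{itemize}
\item[(i)] If $f$ does not have complex multiplication, then $\cL_{f,\xi}\in\ch X_{f,\xi}$.
\item[(ii)] If $\ch X_{f,\xi}=(\cL_{f,\xi})$, then the conclusions of Theorems \ref{T1} and \ref{T2} hold for every pair $(\bff,\xi')$ with $\bar\rho_\bff\simeq\bar\rho_f$ and $\xi'\equiv\xi\bmod\varpi$.
\end{itemize}
\end{theorem}

Wan's divisibility was extended to non-ordinary forms by Castella, Liu and Wan \cite{CLW}. Equalities in two variables were proved on the trivial branch by Castella and Wan \cite{CW} and by Burungale, Castella and Skinner \cite{BCS}. These results assume residual irreducibility, as does the higher weight work of Xu \cite{Xu}. At Eisenstein primes, the closest results we know are in one variable and on the trivial branch. They are the anticyclotomic theorems, under the Heegner hypothesis, of Castella, Grossi, Lee and Skinner \cite{CGLS,CGS} and of Keller and Yin \cite{KY}. Jha, Shekhar and Vangala \cite{JSV} prove a cyclotomic Rankin--Selberg main conjecture modulo $p$ when the form of lower weight is residually reducible.

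The plan of the proof is that of Greenberg and Vatsal \cite{GV}, also followed in \cite{EPW,CGLS}: one divisibility, together with a non-trivial equality modulo $\varpi$, forces equality. There are three steps.

(1) We show that $\cL^\Sigma_{f,\xi}$ depends linearly and integrally on the $q$-expansion of $f$. Modulo $\varpi$ it is then a product of two Katz $p$-adic $L$-functions, to which Rubin's theorem applies. The point is to bound the congruence ideal of a CM family by CM periods. Such bounds go back to Hida and Tilouine \cite{HT}; see \cite{BSTW,BSV} for recent work on the CM part of the cohomology of modular curves. We give a direct argument with modular symbols, which works on every branch and over group rings.

(2) The Beilinson--Flach elements of Kings, Loeffler and Zerbes \cite{KLZ} show that a zero of the characteristic power series is a zero of the $p$-adic $L$-function. This uses no residual hypothesis. However, it ignores multiplicities and excludes finitely many divisors.

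(3) We remove both defects by adding variables which parametrize characters ramified at auxiliary primes. In the limit, the characteristic power series has leading term $S_1\cdots S_d$ at a given zero, so it is square-free there and prime to the excluded divisors. The primes are those of Kolyvagin's method. The limit is taken as in Taylor--Wiles patching, in the form with ultrafilters used by Sweeting \cite{Sw}.

Section 2 contains the formulation and the algebraic preliminaries. Sections 3 and 4 carry out step (1), Section 5 step (2), and Section 6 step (3). The theorems are deduced in Section 7.

\section{Background}
Fix an isomorphism $\mathbb C\simeq\mathbb C_p$ inducing $\p$. We enlarge $\cO$ without comment, and assume that $\I$ and $\cO$ have the same residue field $\mathbb F$. Let $-D$ be the discriminant of $K$. Put $R=\cO[[\Gamma]]$, and let $\Psi:G_K\to R^\times$ be the tautological character.

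Frobenius elements are geometric. The representation $V_f$ of an eigenform satisfies $\operatorname{tr}\Frob_\ell=a_\ell(f)$, and likewise for $V_\bff$. A Hecke character has type $(a,b)$ if it sends $(x)$ to $x^a\bar x^b$ for $x\equiv1$ modulo its conductor. We identify it with the Galois character having the same values on Frobenius elements.

The set $\Sigma$ consists of rational primes, and contains $p$ and the primes at which $K$, $\bff$ or $\xi$ is ramified. Let $\Sigma'$ be the set of primes of $K$ above $\Sigma\setminus\{p\}$. Let $\Omega_\infty$ and $\Omega_p$ be the usual CM periods, with $\Omega_p$ a unit, and put $\Omega=\Omega_\infty/\Omega_p$.

\subsection{The Main Conjecture}\label{mc}
In this subsection and the next we also allow $\I=\cO$. Put $\Lambda=\I[[\Gamma]]$. Let $V$ be a representation of $G_{K,\Sigma}$ over $\operatorname{Frac}\I$, and let $T\subset V^*(1)$ be a stable lattice, not necessarily free. Put $\mathbf T=T\otimes\Lambda(\Psi^{-1})$ and $\mathbf A=\mathbf T\otimes_\Lambda\Lambda^\vee$, where $\vee$ is the Pontryagin dual. Define
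$$X^\Sigma(V)=\ker\{H^1(G_{K,\Sigma},\mathbf A)\to H^1(I_\pb,\mathbf A)\}^\vee.$$
Define $X(V)$ by requiring in addition that the classes be unramified at $\Sigma'$. For $v\in\Sigma'$ put
$$P_v=\det\bigl(1-\Frob_v\mid(V\otimes\Psi)^{I_v}\bigr)\in\Lambda.$$
It is non-zero modulo the maximal ideal of $\I$, since $\Frob_v$ is non-trivial in $\Gamma$. The modules $X_{\bff,\xi}$ and $X^\Sigma_{\bff,\xi}$ are those of $V=V_\bff\otimes\xi$, and similarly for a single form.

Fix an integer $k\ge6$. A Hecke character of type $(0,-k)$ is uniquely of the form
$$\eta=\psi\cdot(\chi\circ\Nm)\cdot\Nm^{-k},$$
where $\psi$ has type $(k,0)$ and is unramified at $\pb$, and $\chi$ is a Dirichlet character of $p$-power conductor. The number $\alpha_\psi=\psi(\pb)$ is a $p$-adic unit. Let $f$ be an eigenform of weight two, cuspidal or not. We call $\eta$ \emph{generic} if the Euler factor of $f\otimes\chi$ at $p$ is $1$. If $p^t$ and $w$ are the conductor and root number of $f\otimes\chi$ at $p$, the local constant of $V_f\otimes\eta$ at $\pb$ is $\varepsilon_\pb=w\alpha_\psi^tp^{t(1-k)}$. Put
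\begin{equation}\label{interp}
\cL^\Sigma(f,\eta)=\frac{2\pi i\,(k-1)!\,(k-2)!}{\Omega^{2k}}\cdot\varepsilon_\pb^{-1}\cdot L^\Sigma(V_f\otimes\eta,0).
\end{equation}
In Section 4 we construct $\cL^\Sigma_{\bff,\xi}\in\I^\ur[[\Gamma]]$ taking these values at the points where $\bff$ has weight two and $\xi\Psi$ specializes to a generic $\eta$. Such points are Zariski dense. Its specialization at a member $f$ of the family is $\cL^\Sigma_{f,\xi}$. In both cases we put $\cL=\cL^\Sigma/\prod_{v\in\Sigma'}P_v$.

\begin{conjecture}[{\cite[Conjecture 2.2]{Wan}}]
The modules $X_{\bff,\xi}$ and $X^\Sigma_{\bff,\xi}$ are torsion, and their characteristic ideals are generated by $\cL_{\bff,\xi}$ and $\cL^\Sigma_{\bff,\xi}$.
\end{conjecture}

We label the Galois module as in \cite[Section 1]{CLW}. The labelling of \cite{Wan} is obtained by conjugating $\xi\Psi$ and twisting it by a power of the cyclotomic character and by the nebentypus. Then (\ref{interp}) is the formula for $\cL^{Hida}$ in \cite[Section 7.5]{Wan}, with $\kappa=k$.

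\subsection{Selmer Groups and Determinants}
For a Galois module $Z$ let $C(Z)=\operatorname{Cone}\bigl(R\Gamma(G_{K,\Sigma},Z)\to R\Gamma(K_\pb,Z)\bigr)[-1]$.

\begin{lemma}\label{matrix}
Let $\mathcal A$ be a finite $\Lambda$-algebra, not necessarily commutative, with a continuous homomorphism $G_{K,\Sigma}\to\mathcal A^\times$. There is a square matrix $A$ over $\mathcal A$ such that, for every finitely generated or discrete $\mathcal A$-module $Z$, the complex $C(Z)$ is represented by $A:Z^m\to Z^m$ in degrees $1$ and $2$.
\end{lemma}
\begin{proof}
The complex $C(\mathcal A)$ of right modules is perfect, and $C(Z)=C(\mathcal A)\otimes^{\mathbf L}_{\mathcal A}Z$ (see \cite[Proposition 1.6.5]{FK}). Let $Z$ be simple. Clearly $H^0(C(Z))=0$. By Poitou--Tate duality $H^2(G_{K,\Sigma},Z)\to H^2(K_\pb,Z)$ is onto, because the prime $\p$ is left free. So $H^3(C(Z))=0$. The Euler characteristic formulas show that $H^1(C(Z))$ and $H^2(C(Z))$ have the same order. Hence a minimal projective representative of $C(\mathcal A)$ has just two terms, and their maximal semisimple quotients are isomorphic. So the two terms are isomorphic, and we make them free by adding the same projective module to both.
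\end{proof}

Apply this with any $\mathcal A$ through which the Galois action on $\mathbf T$ factors, and put
$$\cF^\Sigma(V)=\det(A\mid\mathbf T^m).$$
Given finitely many representations of dimension two, we can use a single matrix for all of them, by taking for $\mathcal A$ the image of the group algebra in the product of the endomorphism rings. Amitsur's formula \cite{Am} for the determinant of a sum then gives the following.
\begin{equation}\label{poly}
\parbox{0.86\textwidth}{The elements $\cF^\Sigma(V)$ are the values of a single polynomial over $\Lambda$ at the traces and determinants of finitely many elements of $G_K$ on $V$.}
\end{equation}
So $\cF^\Sigma(V)$ lies in $\Lambda$, commutes with specialization and respects congruences. It is also multiplicative in direct sums.

\begin{lemma}\label{char}
We have $\ch X^\Sigma(V)=(\cF^\Sigma(V))$. If this ideal is non-zero, then $\ch X(V)$ is generated by $\cF(V):=\cF^\Sigma(V)/\prod_{v\in\Sigma'}P_v$.
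\end{lemma}
\begin{proof}
The dual of $H^1(C(\mathbf A))$ is the cokernel of the transpose of $A$ on $\operatorname{Hom}(\mathbf T,\Lambda)^m$. At a height one prime the lattice is free, so the characteristic ideal of this cokernel is $(\cF^\Sigma(V))$. It differs from $X^\Sigma(V)$ by subquotients of the duals of $H^0(K_\pb,\mathbf A)$ and $H^1(G_\pb/I_\pb,\mathbf A^{I_\pb})$. These are killed by $\det(1-g\mid\mathbf T)$ for all $g\in G_\pb$. Since $G_\pb$ has open image in $\Gamma$, they are finite over $\I$, hence pseudo-null.

Put $\mathbf T'=\mathbf A^\vee(1)$. Duality gives an exact sequence
$$\mathfrak S\to\bigoplus_{v\in\Sigma'}\mathbf T'^{I_v}/(\Frob_v-1)\to X^\Sigma(V)\to X(V)\to0,$$
where $\mathfrak S\subset H^1(G_{K,\Sigma},\mathbf T')$ is the Selmer group with the dual conditions. It has the same rank as $X(V)$, namely zero. Modulo a height one prime, $\mathbf T'$ has no invariants, by the argument just given. So $H^1(G_{K,\Sigma},\mathbf T')$ is torsion-free at that prime, and $\mathfrak S$ vanishes there. The term at $v$ has characteristic ideal $(P_v)$.
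\end{proof}

We write $\cF^\Sigma_{\bff,\xi}$, $\cF_{f,\xi}$, and so on, with the evident meaning.

\subsection{Katz $p$-adic $L$-functions}
Let $\mathcal S$ be a finite set of primes of $K$ containing $\p$ and $\pb$. By \cite[Theorem II.4.14]{dS} there is a measure $\mathscr K^{\mathcal S}\in\cO^\ur[[G_{K,\mathcal S}^{\mathrm{ab}}]]$ such that, for $\eta$ of type $(a,-b)$ with $0\le a<b$,
\begin{equation}\label{katz}
\mathscr K^{\mathcal S}(\eta)=(b-1)!\Bigl(\frac{2\pi}{\sqrt D}\Bigr)^a\Omega^{-a-b}\,e(\eta)\,L^{\mathcal S\setminus\{\pb\}}(\eta,0).
\end{equation}
Here $e(\eta)=1-p^{-1}\eta(\pb)^{-1}$ if $\eta$ is unramified at $\pb$, and otherwise $e(\eta)$ is the inverse of the local constant at $\pb$. (The character in \emph{loc.~cit.} is $\fa\mapsto\eta(\bar\fa)^{-1}$.)

\begin{theorem}[Rubin, Gillard]\label{rubin}
Let $\xi_0$ be a character of $G_{K,\Sigma}$ of finite order prime to $p$. Then $\cF^\Sigma(\xi_0)$ and $\mathscr K^\Sigma(\xi_0\Psi)$ generate the same ideal of $R^\ur$, and this ideal is non-zero modulo $\varpi$.
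\end{theorem}

The equality is the two-variable main conjecture \cite{Ru91,Ru94} (see also \cite{JLK}). It is put in this form by \cite[III.1.14]{dS}, the functional equation \cite[II.6.4]{dS} and Lemma \ref{char}. The last assertion follows from the vanishing of the $\mu$-invariant along the $\Z_p$-extension unramified outside $\p$ (\cite{Gi}, \cite[III.2.12]{dS}).

\section{Periods of Theta Series}
Fix an ideal $\ff$ prime to $p$, an integer $r\ge1$, and a multiple $M$ of $D\,\Nm\ff\,p^r$ with the same prime divisors. Let $\mathcal X$ be the set of Hecke characters of type $(k,0)$ modulo $\ff\p^r$, and choose $\psi_0\in\mathcal X$. We view the group ring $B=\cO^\ur[\mathrm{Cl}(\ff\p^r)]$ as a ring of functions on $\mathcal X$, by $[\fa]\mapsto\psi(\fa)/\psi_0(\fa)$. A function on $\mathcal X$ is called \emph{integral} if it lies in $B$.

The series $\theta_\psi=\sum_{(\fa,\ff\p)=1}\psi(\fa)q^{\Nm\fa}$ is a cusp form of weight $k+1$ on $\Gamma_1(M)$. It is an eigenform for all Hecke operators, with $U_p$-eigenvalue $\alpha_\psi$. Let $W_M=\left(\begin{smallmatrix}0&-1\\M&0\end{smallmatrix}\right)$ act with the unitary normalization. For a modular form $h$ of weight $k+1$ on $\Gamma_1(M)$ put
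$$J_{M,\psi}(h)=\Bigl(\frac{2\pi i}{\Omega}\Bigr)^{2k}M^{(k-1)/2}\int_{\Gamma_1(M)\backslash\mathfrak H}\theta_\psi(-\bar z)\,(h|W_M)(z)\,y^{k-1}\,dx\,dy.$$
The Hecke and diamond operators are self-adjoint for this twisted pairing. So they act on $J_{M,\psi}$ by their eigenvalues on $\theta_\psi$. In particular $J_{M,\psi}(eh)=J_{M,\psi}(h)$, where $e$ is the ordinary projector.

\begin{proposition}\label{J}
If $h$ is an ordinary cusp form with coefficients in $\cO^\ur$, then $\psi\mapsto J_{M,\psi}(h)$ is integral.
\end{proposition}

Let $\mathcal P$ be the module of polynomials over $\Z_p$ of degree at most $k-1$, and put $\mathcal V=\operatorname{Hom}(\mathcal P,\Z_p)$.

\begin{lemma}\label{cocycle}
For $\gamma\in\Gamma_1(M)$ and $P\in\mathcal P$, the function $\psi\mapsto(2\pi i/\Omega)^k\int_{\gamma\infty}^\infty\theta_\psi(z)P(z)\,dz$ is integral.
\end{lemma}
\begin{proof}
Put $j_0=\lfloor k/2\rfloor$. Let $j_0\le j\le k-1$, and let $x\in\Q$ have denominator $m$ prime to $M$. We first show that
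\begin{equation}\label{add}
\Bigl(\frac{2\pi i}\Omega\Bigr)^k\int_x^\infty\theta_\psi(z)(z-x)^jdz=\pm\frac{j!\,(2\pi i)^{k-1-j}}{\Omega^k}\sum_{(\fa,\ff\p)=1}e^{2\pi ix\Nm\fa}\,\frac{\psi(\fa)}{\Nm\fa^{j+1}}
\end{equation}
is integral. The sum is defined by analytic continuation.

Sort the ideals by $\mathfrak d=\gcd(\fa,m)$. Then $\mathfrak b=\fa\mathfrak d^{-1}$ runs over the ideals prime to $\mathfrak g=\ff\p m\mathfrak d^{-1}$. Every prime of $K$ dividing the denominator of $x\Nm\mathfrak d$ divides $m\mathfrak d^{-1}$. So $e^{2\pi ix\Nm\fa}$, which lies in $\cO^\ur$, depends only on the ray class of $\mathfrak b$ modulo a large power $\mathfrak g^n$. It therefore suffices to show that the partial $L$-values of $\eta_0=\psi_0\Nm^{-j-1}$ over these ray classes lie in $\cO^\ur$ after multiplication by $j!(2\pi i)^{k-1-j}\Omega^{-k}$.

Form the group ring element with these coefficients. The character $\eta_0$ has type $(k-1-j,-j-1)$, which is in the range of (\ref{katz}). Hence the product of this element with $1-p^j\alpha_{\psi_0}^{-1}[\pb]^{-1}$ is, up to a unit, the image of the Katz measure twisted by $\eta_0$. The multiplier is a unit because $j\ge1$. So (\ref{add}) is integral.

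Since $2j_0\le k$, we can write $P=P_0+P_1$ with $P_x\in\mathcal P$ divisible by $(z-x)^{j_0}$. For $x\in\{0,1\}$ and $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ we have
$$\int_{\gamma\infty}^\infty\theta_\psi P_x\,dz=\int_x^\infty\theta_\psi P_x\,dz-\int_{\gamma^{-1}x}^\infty\theta_\psi(z)\,(cz+d)^{k-1}P_x(\gamma z)\,dz.$$
The last polynomial lies in $\mathcal P$ and vanishes to order at least $j_0$ at $\gamma^{-1}x$, whose denominator $a-cx$ is prime to $M$. So both terms are $\Z_p$-linear combinations of the integrals in (\ref{add}).
\end{proof}

Put $\HH=eH^1(\Gamma_1(M),\mathcal V)$, let $\HH_P$ be its parabolic part, and let $\mathfrak h$ be the ordinary cuspidal Hecke algebra over $\Z_p$ of weight $k+1$ and level $M$. We use the following results of Hida and Ohta, valid for $p\ge5$.
\begin{itemize}
\item[(H1)] $\HH$ and $\HH/\HH_P$ are free over $\Z_p$. The module $\HH_P$ contains a free $\mathfrak h$-module of rank one as a $\Z_p$-direct summand.
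\item[(H2)] If $p^r\|M$, then $\mathfrak h$ is free over $\Z_p[\Delta_r]$, where $\Delta_r=(1+p\Z_p)/(1+p^r\Z_p)$ acts by diamond operators.
\end{itemize}
They are the specializations, under the control theorems, of the corresponding statements over the weight algebra \cite{Hi86,Oh95,Oh}; see also \cite[Section 7.2]{KLZ}. Ohta works with the adjoint projector, which $W_M$ exchanges with $e$.

\begin{proof}[Proof of Proposition \ref{J}]
Write $[h]$ for the Eichler--Shimura class of a cusp form. By Lemma \ref{cocycle} and (H1), the classes $(2\pi i/\Omega)^k[\theta_\psi]$ are the values of an element $\delta\in\HH_P\otimes B$.

The pairing $(\mu,\mu')\mapsto(\mu\otimes\mu')((1+Mzz')^{k-1})$ on $\mathcal V$ has values in $\Z_p$. It is invariant when $\Gamma_1(M)$ acts on the second factor through conjugation by $W_M$. So cup product gives a $\Z_p$-valued pairing $\langle\ ,\ \rangle$ on $\HH_P$. Let $\iota$ be the involution of $\HH_P$ induced by $z\mapsto-\bar z$. It commutes with $\mathfrak h$ and exchanges the holomorphic and antiholomorphic classes. Writing the cup product as an integral gives
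$$\langle\iota\delta_\psi,[h]\rangle=\pm(2i)^k(2\pi i/\Omega)^{-k}J_{M,\psi}(h),\qquad\langle\iota\delta_\psi,\iota[h]\rangle=0.$$

Define an endomorphism of $\HH_P\otimes B$ by
$$\mathsf T(x)=\pm(2i)^{-k}\bigl(\langle\iota\delta,x\rangle\,\delta+\langle\iota\delta,\iota x\rangle\,\iota\delta\bigr).$$
It commutes with $\iota$. At $\psi$ it acts on ordinary cusp forms by $h\mapsto J_{M,\psi}(h)\theta_\psi$, and this map commutes with $\mathfrak h$. The space of ordinary cusp forms is the linear dual of $\mathfrak h$, so every endomorphism commuting with $\mathfrak h$ lies in $\mathfrak h\otimes\mathbb C_p$. Thus $\mathsf T_\psi\in\mathfrak h\otimes\mathbb C_p$ for each $\psi$. By (H1), $\operatorname{End}(\HH_P)/\mathfrak h$ is torsion-free. Hence $\mathsf T\in\mathfrak h\otimes B$, and $J_{M,\psi}(h)=a_1(\mathsf T_\psi h)$ is integral.
\end{proof}

We record a consequence for congruence ideals. We have $\Gamma=\Gamma_\p\times\Gamma^{\mathrm{cyc}}$, where $\Gamma_\p$ corresponds to the $\Z_p$-extension unramified outside $\p$. Accordingly $\xi\Psi$ is the product of a character $\boldsymbol\psi$ unramified at $\pb$, with values in $R_\p=\cO^\ur[[\Gamma_\p]]$, and a character of $\Gal(K(\mu_{p^\infty})/K)$. Let $\ff$ now be the prime-to-$p$ conductor of $\xi$. Then $\bfg=\sum_{(\fa,\ff\p)=1}\boldsymbol\psi(\fa)q^{\Nm\fa}$ is a CM Hida family, new of tame level $N_\bfg=D\,\Nm\ff$. Let $\ell_\bfg$ be the Hecke-equivariant functional on $R_\p$-adic ordinary cusp forms of this level, with values in $\operatorname{Frac}R_\p$, such that $\ell_\bfg(\bfg)=1$.

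\begin{corollary}\label{cong}
There is an element $\mathcal C_\bfg\in R_\p$ whose value at each $\psi$ of type $(k,0)$ modulo $\ff\p^r$ is $\alpha_\psi^{-r}p^{1-r}J_{N_\bfg p^r,\psi}(\theta_\psi)$. The functional $\mathcal C_\bfg\ell_\bfg$ has values in $R_\p$.
\end{corollary}
\begin{proof}
Let $B_r$ be the quotient of $R_\p$ corresponding to these $\psi$. It is a quotient of $B$, and $R_\p=\varprojlim B_r$. An $R_\p$-adic form $\mathbf h$ gives a form $h_r$ of weight $k+1$ and level $M=N_\bfg p^r$ over $B_r$, on which $\Delta_r$ acts by the nebentypus $\varepsilon$ of $\bfg$. By (H2), $h_r=\sum_{a\in\Delta_r}\varepsilon(a)^{-1}\langle a\rangle h'$ for an ordinary cusp form $h'$ over $B_r$. So $\alpha_\psi^{-r}p^{1-r}J_{M,\psi}(h_r)=\alpha_\psi^{-r}J_{M,\psi}(h')$ lies in $B_r$.

These elements are compatible as $r$ varies, because taking the trace gives $J_{Mp,\psi}(h)=p\alpha_\psi J_{M,\psi}(h)$ for $h$ of level $M$. Their limit is a Hecke-equivariant functional of $\mathbf h$ with values in $R_\p$. It equals $\mathcal C_\bfg\ell_\bfg$, where $\mathcal C_\bfg$ is its value on $\bfg$.
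\end{proof}

\section{$p$-adic Interpolation}
\subsection{An Integral Measure}
Let $\ff$ be an ideal whose set of prime divisors is $\Sigma'$, and put $\mathcal G=\Gal(K(\ff p^\infty)/K)$. Let $N_0$ be an integer supported on $\Sigma\setminus\{p\}$.

\begin{proposition}\label{measure}
There is an $\cO$-linear map $f\mapsto\cL^\Sigma(f)$ from $\bigcup_sM_2(\Gamma_1(N_0p^s),\cO)$ to $\cO^\ur[[\mathcal G]]$ with the following properties. The measure $\cL^\Sigma(f)$ depends only on the $a_n(f)$ with $n$ prime to $\Sigma$. If $f$ is a normalized eigenform, its value at a generic $\eta$ is (\ref{interp}).
\end{proposition}
\begin{proof}
We follow Hida's method \cite{Hi88}, with $J_{M,\psi}$ in place of his projector. Choose a sufficiently divisible $N$ supported on $\Sigma\setminus\{p\}$. For $\chi$ of $p$-power conductor put
$$f_\chi=\sum_{(n,\Sigma)=1}\chi(n)a_n(f)q^n,\qquad f^*_\chi=\sum_{(n,\Sigma)=1}\chi(n)^{-1}a_n(\langle n\rangle_p^{-1}f)q^n,\qquad f_\chi^\sharp=f^*_\chi|W'.$$
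Here $\langle n\rangle_p$ is the diamond operator at $p$, and $W'$ is the prime-to-$p$ factor of $W_{Np^s}$. The operator $W'$ does not depend on $s$, and it preserves $\cO^\ur$-integrality by the $q$-expansion principle on the Igusa tower. If $f$ is a normalized eigenform and $\eta$ is generic, then $f_\chi$ is new at $p$ of conductor $p^t$. The $p$-factor of $W_{Np^t}$ acts on it through the local root number (\cite{AL}, \cite[Section 5]{Hi88}), so that
\begin{equation}\label{AL}
f_\chi|W_{Np^t}=w\,f^\sharp_\chi.
\end{equation}

For $M=Np^s$ with $s$ large, put $E_M=\sum_{(c,d)\equiv(0,1)\bmod M}(cz+d)^{1-k}$ and
$$G_M=\frac{M^{(k-1)/2}(k-2)!}{(-2\pi i)^{k-1}}\,E_M|W_M=\sum_{d\equiv1\bmod M}\operatorname{sgn}(d)^{k-1}\sum_{n\ge1}n^{k-2}q^{|d|n}.$$
This form has integer coefficients. It vanishes at the cusps which are $\Gamma_0(p^s)$-equivalent to $\infty$, and therefore $e(f^\sharp_\chi G_M)$ is a cusp form. As $\chi$ runs over the characters modulo $p^r$, the $f_\chi^\sharp$ are the values of one form with coefficients in $\cO^\ur[(\Z/p^r)^\times]$. By Proposition \ref{J}, the function
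\begin{equation}\label{def}
(\psi,\chi)\longmapsto\alpha_\psi^{-s}J_{M,\psi}(f^\sharp_\chi G_M)
\end{equation}
therefore lies in $B[(\Z/p^r)^\times]$. It is linear in $f$.

To compute it we may assume that $f$ has a nebentypus $\varepsilon_f$. Let $\varepsilon_\theta$ be that of $\theta_\psi$. We unfold $E_M$; everything converges absolutely because $k\ge6$. With the unit $u=\pm(i/2)^kN^{k-1}$, the value of (\ref{def}) is
$$u\,\frac{2\pi i\,(k-1)!\,(k-2)!}{\Omega^{2k}}\;\alpha_\psi^{-s}p^{s(k-1)}\,L^\Sigma(\varepsilon_\theta\varepsilon_f\chi^2,k-1)\sum_{n\ge1}\frac{a_n(\theta_\psi)\,a_n(f_\chi^\sharp|W_M)}{n^k}.$$
We have $(f_\chi^\sharp|W_{Mp})(z)=p\,(f_\chi^\sharp|W_M)(pz)$ and $a_{pn}(\theta_\psi)=\alpha_\psi a_n(\theta_\psi)$. So this value is independent of $s$. In the generic case (\ref{AL}) gives $f_\chi^\sharp|W_M=w^{-1}p^{s-t}f_\chi(p^{s-t}z)$, and the value becomes $u\,\cL^\Sigma(f,\eta)$.

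Finally, $\mathcal G=\Gal(K(\ff\p^\infty)/K)\times\Z_p^\times$. We divide (\ref{def}) by $u$, take the limit over $r$, and twist by the inverse of $\psi_0\Nm^{-k}$.
\end{proof}

The image of $\cL^\Sigma(f)$ under $\xi\Psi$ is $\cL^\Sigma_{f,\xi}$. By linearity the proposition applies to forms with coefficients in any finite flat $\cO$-algebra. We apply it to the weight two quotients $\I/((1+W)^{p^s}-1)$ and pass to the limit to obtain $\cL^\Sigma_{\bff,\xi}$. Linearity also gives the following.

\begin{corollary}\label{congL}
If $a_n(f)\equiv a_n(f')$ for all $n$ prime to $\Sigma$ and $\xi\equiv\xi'$, both modulo $\varpi^j$, then $\cL^\Sigma_{f,\xi}\equiv\cL^\Sigma_{f',\xi'}\bmod\varpi^j$.
\end{corollary}

\subsection{Primitive $p$-adic $L$-functions}
Let $f$ be an ordinary newform of weight two. Chen and Hsieh \cite{CH}, refining \cite{Hi88}, construct the primitive Rankin--Selberg $p$-adic $L$-function of any two primitive Hida families. Its denominators lie in the coefficient ring of the dominant family. Take $\bfg$ as the dominant family, and specialize the other family to $f$. This gives an element
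$$\mathcal D\in\operatorname{Frac}(R_\p)\otimes_{R_\p}R^\ur.$$
Its period is the Petersson product of $\theta_\psi$ with its Atkin--Lehner transform. In our notation, up to a unit of $R^\ur[1/p]$, its value at a generic $\eta$ is $\mathcal C_\bfg(\psi)^{-1}$ times (\ref{interp}) with the Euler factors at $\Sigma'$ restored. Hence
\begin{equation}\label{hida}
\cL_{f,\xi}=\mathcal C_\bfg\cdot\mathcal D\quad\text{up to a unit of }R^\ur[1/p].
\end{equation}

\begin{corollary}\label{prim}
Let $\nu:G_{K,\Sigma}\to\Delta$ be a homomorphism to a finite abelian $p$-group. The image of $\cL^\Sigma(f)$ in $R^\ur[\Delta]$ under $\xi\Psi\nu$ is divisible by the product of the Euler factors at those $v\in\Sigma'$ where $\nu$ is unramified.
\end{corollary}
\begin{proof}
Write $R^\ur[\Delta]=R_\p[\Delta][[Z]]$, with $Z$ the cyclotomic variable. The product $P$ of the Euler factors is non-zero modulo the maximal ideal of $R_\p[\Delta]$, so we can perform Weierstrass division by it. At each character of $\Delta$, (\ref{hida}) shows that the measure becomes divisible by $P$ after multiplication by a non-zero element of $R_\p$. So the remainder vanishes at every character.
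\end{proof}

\section{Beilinson--Flach Elements}\label{BF}
In this section and the next, $f$ is an ordinary newform of weight two without complex multiplication.

\subsection{Galois Images}
Let $G''$ be the closed second derived subgroup of $G_K$, and put $H=G''\cap\ker\rho_f$. The group $G''$ acts trivially on characters and on $\Q(\mu_{p^\infty},p^{1/p^\infty})$.

\begin{lemma}\label{image}
The group $\rho_f(G'')$ has a semisimple Lie algebra which acts absolutely irreducibly on $V_f$. There is $\tau_0\in G''$ such that $\rho_f(\tau_0)$ is unipotent and non-trivial.
\end{lemma}
\begin{proof}
The $\Q_p$-Lie algebra $\mathfrak l$ of the image of $\rho_f$ acts absolutely irreducibly \cite[Section 4]{Ri77}. So it is the sum of scalars and a semisimple algebra $\mathfrak s$, and $\mathfrak s$ is the Lie algebra of $\rho_f(G'')$. By ordinarity, inertia at $p$ supplies an element of $\mathfrak l$ with eigenvalues $0$ and $1$. Its adjoint action decomposes $\mathfrak l$ over $\Q_p$ into eigenspaces with eigenvalues $0$ and $\pm1$. By irreducibility the eigenspace for $1$ is non-zero. It lies in $\mathfrak s$ and consists of nilpotent elements.
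\end{proof}

\begin{lemma}\label{cheb}
Let $G$ be $G_K$ or $G_\Q$. Let $U$ be an irreducible representation of $G$ whose restriction to $G''$ is a sum of copies of $V_f$, and put $U'=U^*(1)$. Let $\tau\in G$ fix $\mu_{p^\infty}$ and satisfy $\dim U/(\tau-1)U=1$. For non-zero $c\in H^1(G,U)$ and $c'\in H^1(G,U')$, there is $\sigma\in\tau H$ with $c(\sigma)\notin(\tau-1)U$ and $c'(\sigma)\notin(\tau-1)U'$.
\end{lemma}
\begin{proof}
We have $U^{G''}=0$, and $H^1(\rho_f(G''),U)=0$ by the theorems of Lazard and Whitehead. So $c|_H$ is a non-zero equivariant homomorphism, and its image spans $U$. The same holds for $c'$. A group is not the union of two proper subgroups, so for some $h\in H$ both $c(h)$ and $c'(h)$ are non-zero modulo $\tau-1$. Then $\sigma=\tau h^m$ works for all but at most two integers $m$.
\end{proof}

\subsection{Vanishing of Selmer Groups}
Fix a prime $c_0>3$ outside $\Sigma$. Consider characters $\eta=\xi\nu\Psi_x$, where $x$ is a $\bar\Q_p$-point of $R$ and $\nu$ has finite order and is unramified above $\Sigma\cup\{c_0\}$. Put $V=V_f\otimes\eta$ and $V'=V^*(1)$. Let $\Sel(V)\subset H^1(K,V)$ consist of the classes which are unramified outside $p$ and trivial at $\p$. Define $\Sel(V')$ in the same way with $\pb$ in place of $\p$. Let $V'^+\subset V'|_{G_\pb}$ be the line given by the ordinary filtration of $f$.

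Let $\bfg$ be the CM family of $\xi\nu$, and $\bff$ the family through $f$. Kings, Loeffler and Zerbes attach to them Galois modules $M(\bfg)^*$ and $M(\bff)^*$, each having at $p$ a submodule $F^+$ with unramified quotient $F^-$. They construct classes $\mathrm{BF}_m$ over $\Q(\mu_m)$, for $m$ prime to $pc_0$, in the cyclotomic deformation of $M(\bfg)^*\otimes M(\bff)^*$. We use the following properties, which involve no residual hypothesis.
\begin{itemize}
\item[(B1)] The classes satisfy norm relations of Euler system type \cite[Theorem A]{KLZ}. By \cite[Lemma 9.6.1]{Ru00}, suitable integral combinations of their conjugates form an Euler system with the same bottom class.
\item[(B2)] At $p$, every $\mathrm{BF}_m$ maps to zero in the cohomology of $F^-\otimes F^-$ \cite[Proposition 8.1.7]{KLZ}.
\item[(B3)] There is a linear functional on the local $H^1$ of the deformation of $F^-M(\bfg)^*\otimes F^+M(\bff)^*$ which sends $\mathrm{BF}_1$ to Hida's imprimitive $p$-adic $L$-function, times a unit and a smoothing factor. Its denominators are bounded by the congruence ideal of $\bfg$, that is, by the values of $\ell_\bfg$ \cite[Proposition 10.1.1, Theorem 10.2.2]{KLZ}.
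\end{itemize}
At $f$ and $\eta$, the smoothing factor is $c_0^2-b_0\,\eta((c_0))^{-1}$, where $b_0$ depends only on $f$ and $c_0$. Comparing the interpolation formulas of \cite{KLZ} and \cite{CH}, the imprimitive function is $\mathcal D$ times a divisor of $\prod_{v\in\Sigma'}P_v$, up to a unit of $R^\ur[1/p]$. Indeed the two complex $L$-functions differ only at primes dividing both levels.

We call $\eta$ \emph{regular} if the following hold.
\begin{itemize}
\item[(a)] For $v\mid p$, no constituent of $V|_{G_v}$ or $V'|_{G_v}$ is trivial.
\item[(b)] The characters $\eta$ and $\eta^c$ differ on $I_\p$.
\item[(c)] The smoothing factor and the $P_v$ for $v\in\Sigma'$ are non-zero at $\eta$.
\end{itemize}
Each condition is ensured by excluding finitely many values of $\eta$ on a fixed element of $G_K$. Thus there is a finite set $\mathcal E$ of pairs $(\gamma,b)\in G_K\times\cO$, independent of $x$ and $\nu$, such that $\eta$ is regular if $\eta(\gamma)\ne b$ for all $(\gamma,b)\in\mathcal E$. We can and do take every such $\gamma$ to have non-trivial image in $\Gamma$.

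\begin{lemma}\label{ES}
Suppose that $\eta$ is regular and $\cL_{f,\xi\nu}(x)\ne0$. There is an Euler system $(z_F)$ for a lattice in $U'=\operatorname{Ind}_K^\Q V'$ such that the $\pb$-components of all its classes come from $V'^+$. The $\pb$-component of $z_\Q$ spans the line $H^1(K_\pb,V'^+)$.
\end{lemma}
\begin{proof}
Tensor $M(\bfg)^*$ with the localization of $\cO[[\Gamma_\p]]$ at $x$, a discrete valuation ring, and divide by torsion. By (b) the representation $\operatorname{Ind}\boldsymbol\psi_x$ is irreducible, so the fibre of this lattice is its dual. In particular Eisenstein series do not affect the congruence ideal at $x$. By (b) again, $\boldsymbol\psi_x$ is ramified at $\p$, so the unramified quotient $F^-$ specializes to the summand at $\pb$. Specializing (B1) and (B2) gives the first assertion.

By (a), the local $H^1$ in (B3), specialized to $f$, localized at $x$ and taken modulo torsion, is free of rank one with fibre $H^1(K_\pb,V'^+)$. This line injects into $H^1(K_\pb,V')$. By Corollary \ref{cong}, the product of $\mathcal C_\bfg$ and the functional in (B3) has no pole at $x$. By (\ref{hida}) and (c), its value on $\mathrm{BF}_1$ does not vanish at $x$. So $\mathrm{BF}_1$ has non-zero image in the fibre.
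\end{proof}

\begin{proposition}\label{radical}
Suppose that $\eta$ is regular, and that $\nu$ is ramified at some split prime $\lambda$ and unramified at $\bar\lambda$. If $\cL_{f,\xi\nu}(x)\ne0$, then $\Sel(V)=0$.
\end{proposition}
\begin{proof}
Put $U=\operatorname{Ind}_K^\Q V$. Its restriction to $G_K$ is the sum of $V_f\otimes\eta$ and $V_f\otimes\eta^c$. These are distinguished by their ramification at $\lambda$, so $U$ is irreducible. Choose $\tau_1\in I_\lambda$ with $\nu(\tau_1)=\zeta\ne1$, and put $\tau=\tau_0\tau_1$. Then $\tau$ fixes $\Q(\mu_{p^\infty},p^{1/p^\infty})$ and acts on $U$ as $\zeta\rho_f(\tau_0)\oplus\rho_f(\tau_0)$. So $\dim U/(\tau-1)U=1$.

Suppose that $0\ne s\in\Sel(V)\subset H^1(\Q,U)$, and scale $s$ to be integral. The class $z_\Q$ is unramified outside $p$, being a universal norm. Since $s$ is trivial at $\p$, global reciprocity shows that $s$ and $z_\Q$ are orthogonal at $\pb$. By Lemma \ref{ES}, $s$ is orthogonal to $H^1(K_\pb,V'^+)$.

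Choose $\sigma\in\tau H$ as in Lemma \ref{cheb} for $s$ and $z_\Q$. Given $n$, choose a prime $\ell$ whose Frobenius is sufficiently close to $\sigma$, and let $\kappa_\ell$ be the Kolyvagin derivative class modulo $p^n$ \cite[Section 4.4]{Ru00}. We consider its local pairings with $s$, which have values in $\cO/p^n$.

Away from $p$ and $\ell$ they vanish, by \cite[Theorem 4.5.1]{Ru00}.

For the pairing at $p$, let $F$ be the subfield of degree $p^n$ of $\Q(\mu_\ell)$. Since $p$ is a $p^n$-th power modulo $\ell$, it splits completely in $F$. Modulo $p^n$ the derivative operator factors through the norm to $F$. So $\kappa_\ell|_F$ is an integral combination of conjugates of $z_F$, up to a class killed by a power of $p$ independent of $n$ and $\ell$. (This power kills the $G_\Q$-invariants of $U'$ modulo its lattice.) The localizations of $z_F$ above $p$ are classes over $\Q_p$, and they are orthogonal to $s$ by Lemma \ref{ES}. So a fixed power of $p$ kills the pairing at $p$.

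At $\ell$, by \cite[Theorem 4.5.4]{Ru00}, the singular part of $\kappa_\ell$ is the image of $z_\Q(\sigma)$ under the finite-singular comparison map. This is the reduction of a fixed map which, after inverting $p$, is an isomorphism from $U'/(\sigma-1)U'$ to $U'^{\sigma=1}$ \cite[Corollary A.2.7]{Ru00}. By the choice of $\sigma$, the pairing at $\ell$ is a unit times the reduction of a fixed non-zero element of $\cO$.

For large $n$ the sum of the local pairings is therefore non-zero. This contradicts reciprocity.
\end{proof}

\section{Deformation at Auxiliary Primes}
\begin{proposition}\label{div}
If $\cF_{f,\xi}\not\equiv0\bmod\varpi$, then $\cF_{f,\xi}$ divides $\cL_{f,\xi}$ in $R^\ur$.
\end{proposition}

The proof occupies this section. Note that $\cL_{f,\xi}\in R^\ur$ by Corollary \ref{prim}.

\subsection{Choosing the Primes}
Fix $\sigma_0\in G_{K(\mu_{p^\infty})}$ with non-trivial image in $\Gamma$. Choose a basis $\gamma_1,\gamma_2$ of $\Gamma$ such that $\cF_{f,\xi}$ is non-zero modulo $(\varpi,\gamma_2-1)$, and such that neither $\sigma_0$ nor any $\gamma$ occurring in $\mathcal E$ maps into $\gamma_2^{\Z_p}$. This excludes only finitely many subgroups $\gamma_2^{\Z_p}$.

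Put $X=\gamma_1-1$. By Weierstrass division in $X$, it suffices to prove the divisibility on infinitely many lines $\gamma_2=1+y$ with $y\in p\Z_p$. Only finitely many points of $R$ have $H^0(K_v,V)\ne0$ or $H^0(K_v,V')\ne0$ for some $v\mid p$. We fix a line avoiding them, and write $\cF(X)$ and $\cL(X)$ for the restrictions to it.

Let $x_0\in\cO$ be a zero of $\cF$, and let $\pi:\cO^\ur\to\cO$ be an $\cO$-linear map, applied to coefficients. Such maps separate the points of $\cO^\ur$. So it suffices to prove that
\begin{equation}\label{goal}
\operatorname{ord}_{x_0}\cF\le\operatorname{ord}_{x_0}\pi(\cL).
\end{equation}

Let $V$ and $V'$ be the representations at $x_0$, with $\nu=1$. By duality $\Sel(V)$ and $\Sel(V')$ have the same dimension $d$. Applying Lemma \ref{cheb} $d$ times, we find $\sigma_1,\dots,\sigma_d\in\tau_0H$ such that the evaluation maps
\begin{equation}\label{eval}
\Sel(V)\to\bigoplus_{i=1}^dV/(\sigma_i-1)V,\qquad\Sel(V')\to\bigoplus_{i=1}^dV'/(\sigma_i-1)V'
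\end{equation}
are isomorphisms. Since $\rho_f(G'')$ is Zariski dense in $\mathrm{SL}_2$, we can multiply $\sigma_0$ by an element of $G''$ so that $\sigma_0-1$ is invertible on $V$.

Let $p^a$ be the $p$-part of the class number of $K$. Let $\lambda$ be a prime with $\Nm\lambda\equiv1\bmod p^n$. By class field theory there is a homomorphism $G_K\to\Z/p^n$, unramified outside $\lambda$, which sends a generator of tame inertia at $\lambda$ to $p^a$.

For each $n>a$ choose primes $\lambda_0,\dots,\lambda_d$ of degree one, with distinct residue characteristics outside $\Sigma\cup\{c_0\}$ and with $\Nm\lambda_i\equiv1\bmod p^n$, together with such homomorphisms $\nu_0,\dots,\nu_d$. We require that
$$\Frob_{\lambda_i}\to\sigma_i\ \text{ in }G_{K,\Sigma}\text{ as }n\to\infty,\qquad\nu_0(\Frob_{\lambda_i})=p^a\ \text{ for }i\ge1.$$
This is possible by Chebotarev's theorem. We choose $\lambda_0$ first, and for $i\ge1$ we approximate the product of $\sigma_i$ and the inertia generator at $\lambda_0$. Put
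$$\mathcal R=\cO[[X,S_0,\dots,S_d]],\qquad\mathcal R_n=\mathcal R/((1+S_i)^{p^n}-1)_i,\qquad\boldsymbol\eta_n=\xi\Psi\prod_i(1+S_i)^{\nu_i}.$$

Let $C_n$ be the Selmer complex \cite{Ne} over $\mathcal R_n$ of the free lattice in $(V_f\otimes\boldsymbol\eta_n)^*(1)$ obtained from $T$. We impose the zero condition at $\pb$, no condition at $\p$ or at the $\lambda_i$, and the unramified condition defined by $T^{I_v}$ at $v\in\Sigma'$. This complex is perfect and commutes with base change. As in Lemma \ref{matrix} it is given by a square matrix $A_n$ in degrees $1$ and $2$. The size of $A_n$ can be taken independent of $n$, because the number of auxiliary primes is fixed. Put $\cF_n=\det A_n$.

Let $\cL_n\in\mathcal R_n^\ur$ be the $p$-adic $L$-function of $f$ and $\boldsymbol\eta_n$ from which only the tame Euler factors at $\lambda_0,\dots,\lambda_d$ are removed. It exists by Corollary \ref{prim}. On the locus $S_i=0$, both $\cF_n$ (up to a unit) and $\cL_n$ are the product of the Euler factor $P_{\lambda_i}$ and the corresponding function formed without $\lambda_i$. With no auxiliary primes these functions are $\cF$ and $\cL$. Finally put $E_n=\prod_{(\gamma,b)\in\mathcal E}(\boldsymbol\eta_n(\gamma)-b)$.

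\subsection{The Limit}
Fix a non-principal ultrafilter on the set of $n$. Lift $A_n$, $\pi(\cL_n)$ and $E_n$ to the compact ring $\mathcal R$, and let $A_\infty$, $\cL_\infty$ and $E_\infty$ be their limits. Put $\cF_\infty=\det A_\infty$.

Write $\omega=(1+S_0)^{p^a}-1$. For $i\ge1$, the element $\sigma_i$ is unipotent on $V_f$ and trivial under $\xi\Psi$. So $P_{\lambda_i}$ tends to $\omega^2$ on the locus $S_1=\dots=S_d=0$. On this locus we therefore have, up to units,
\begin{equation}\label{restrict}
\cF_\infty=\omega^{2d}\cF^0,\qquad\cL_\infty=\omega^{2d}\cL^0,\qquad\text{with}\quad\cF^0(X,0)=P_0\cF,\quad\cL^0(X,0)=P_0\,\pi(\cL).
\end{equation}
Here $\cF^0,\cL^0\in\cO[[X,S_0]]$, and $P_0=\det(1-\sigma_0\mid V_f\otimes\xi\Psi)$. By the choice of $\gamma_2$, the element $P_0$ is non-zero modulo $\varpi$.

\begin{lemma}\label{lead}
In the expansion of $\cF_\infty$ in powers of $X-x_0,S_0,\dots,S_d$, the homogeneous part of lowest degree is a non-zero multiple of $S_1\cdots S_d$.
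\end{lemma}
\begin{proof}
Over a finite quotient of $\mathcal R$, the matrix $A_\infty$ agrees with $A_n$ for a set of $n$ in the ultrafilter. So its cohomology is the ultraproduct of the cohomology of the $C_n$. Exact sequences, cup products and dualities pass to this ultraproduct, and then to inverse limits of finite quotients. We may then invert $p$.

Let $H^1_\infty$ and $H^2_\infty$ be the kernel and cokernel of $A_\infty$ at the point $(x_0,0)$. In the limit, the singular quotient of $H^1(K_{\lambda_i},V')$ is $V'^{\sigma_i=1}$, and $H^2(K_{\lambda_i},V')$ is $V'/(\sigma_i-1)V'$. Both vanish for $i=0$. Comparison with the complex without auxiliary primes gives an exact sequence
$$0\to\Sel(V')\to H^1_\infty\to\bigoplus_{i=1}^dV'^{\sigma_i=1}\to\Sel(V)^*\to H^2_\infty\to\bigoplus_{i=1}^dV'/(\sigma_i-1)V'\to0.$$
The middle map is dual to the first map in (\ref{eval}). Hence $H^1_\infty=\Sel(V')$ and $H^2_\infty=\bigoplus_iV'/(\sigma_i-1)V'$.

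Over the local ring at $(x_0,0)$, the matrix $A_\infty$ is thus equivalent to the sum of an invertible matrix and a $d\times d$ matrix vanishing at the point. The linear part of the latter is the connecting map from $H^1_\infty$ to $H^2_\infty$ for the first-order deformation. Its $i$-th component is, up to sign, the local cup product at $\lambda_i$ with the logarithmic derivative of $\boldsymbol\eta_n$. A class $c\in\Sel(V')$ is unramified at $\lambda_i$, and the cup product of two unramified classes is zero. So only $(1+S_i)^{\nu_i}$ contributes, and the component is $p^aS_i\,c(\sigma_i)$ up to a unit. The lemma follows from the second isomorphism in (\ref{eval}).
\end{proof}

Call a point of $\mathcal R$ \emph{special} if each $1+S_i$ takes as value a root of unity of $p$-power order greater than $p^a$. Let $b(S)\in\cO[[S_0,\dots,S_d]]$ be a non-zero coefficient of $\cF_\infty$ as a power series in $X$.

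\begin{lemma}\label{zeros}
The element $b\,E_\infty\cL_\infty$ vanishes at every special zero of $\cF_\infty$.
\end{lemma}
\begin{proof}
Consider first a special zero of $\cF_n$ at which $E_n\ne0$. The corresponding character is regular and is ramified at every $\lambda_i$. So $H^2(C_n)$ at this point, which is non-zero, is dual to the Selmer group in Proposition \ref{radical}. That proposition, with $\lambda=\lambda_0$, shows that $\cL_n$ vanishes at the point. The same applies to all its conjugates over $\cO$, so $\pi(\cL_n)$ vanishes there too.

Now let $(x,\zeta-1)$ be a special zero of $\cF_\infty$ with $b(\zeta-1)\ne0$. The series $\cF_n(X,\zeta-1)$ converge to the non-zero series $\cF_\infty(X,\zeta-1)$. By continuity of roots, $x$ is a limit of zeros $x_n$ of these series. Since $E_n\pi(\cL_n)$ vanishes at $(x_n,\zeta-1)$, its limit vanishes at $(x,\zeta-1)$.
\end{proof}

Call a prime element $Q\in\mathcal R$ \emph{good} if its image in $\mathbb F[[X,S_0]]=\mathcal R/(\varpi,S_1,\dots,S_d)$ is non-zero and has a prime factor other than $S_0$.

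\begin{lemma}\label{dense}
If $Q$ is good, then its special zeros are Zariski dense in $\operatorname{Spec}\mathcal R/Q$.
\end{lemma}
\begin{proof}
Let $g\in\mathcal R/Q$ be non-zero. We find a special zero of $Q$ at which $g\ne0$. Write $\Phi_m$ for the $p^m$-th cyclotomic polynomial.

By descending induction on $j$ we construct quotient domains $\mathcal B_j$ of $\mathcal R/Q$ of dimension $j+2$ in which $g\ne0$. Each will have a prime $\mathfrak q$ of height $j+1$, minimal over $(\varpi,S_1,\dots,S_j)$ and not containing $S_0$. Since $Q$ is good, we can take $\mathcal B_d=\mathcal R/Q$.

Given $\mathcal B_j$ with $j\ge1$, let $\mathfrak r_m\subset\mathfrak q$ be a height one prime containing $\Phi_m(1+S_j)$. If it contained $\varpi$ it would contain $S_j$. Then $\mathfrak q/\mathfrak r_m$, which has height $j$, would be minimal over $j-1$ elements, and this is impossible. So $\varpi\notin\mathfrak r_m$, and the $\mathfrak r_m$ are distinct. Choose $m>a$ with $g\notin\mathfrak r_m$, and put $\mathcal B_{j-1}=\mathcal B_j/\mathfrak r_m$.

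Replace $\mathcal B_0$ by its normalization, a two-dimensional complete local domain, and $\mathfrak q$ by a prime above it. The element $\phi_m=\Phi_m(1+S_0)$ is the sum of $S_0^{p^{m-1}(p-1)}$ and $p$ times a unit. So its order at each height one prime over $p$ is independent of $m$ for large $m$. Suppose that the divisors of $\phi_m$ and $\phi_{m'}$ were both supported over $p$, for large $m\ne m'$. Then their ratio would be a unit. This is impossible modulo $\mathfrak q$, where $S_0$ is a non-zero non-unit.

Hence for infinitely many $m$ there is a height one prime containing $\phi_m$ and not $p$. These primes are distinct, so one with $m>a$ does not contain $g$. It defines the required point.
\end{proof}

\begin{proof}[Proof of Proposition \ref{div}]
Consider the prime factors $Q$ of $\cF_\infty$ in $\mathcal R$ which vanish at $(x_0,0)$. By Lemma \ref{lead} each occurs with multiplicity one, and its leading form divides $S_1\cdots S_d$. A factor $\boldsymbol\eta_\infty(\gamma)-b$ of $E_\infty$ has non-zero derivative in $X$ at this point, by the choice of $\gamma_2$. So no such $Q$ divides $E_\infty$. A good $Q$ does not divide $b(S)$ either, since otherwise its image in $\mathbb F[[X,S_0]]$ would be associate to a series in $S_0$. By Lemmas \ref{zeros} and \ref{dense}, the product of the good $Q$ divides $\cL_\infty$.

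Now put $S_1=\dots=S_d=0$. By (\ref{restrict}) every $Q$ is non-zero modulo $\varpi$ on this locus. If $Q$ is not good, its reduction is a unit times a power of $S_0$, and so is that of $\omega$. The reduction of $\cF^0$ is not divisible by $S_0$. Hence $\cF^0$ is prime to $\omega$ and to the $Q$ which are not good. It follows that $\cF^0$ divides $\cL^0$ in the localization of $\cO[[X,S_0]]$ at $(x_0,0)$. Putting $S_0=0$ and cancelling $P_0$ gives (\ref{goal}).
\end{proof}

\section{Proof of the Theorems}
\begin{lemma}\label{weier}
Let $\mathcal B$ be a complete noetherian local ring with residue characteristic $p$. Let $a,b\in\mathcal B[[\Gamma]]$ be non-zero modulo the maximal ideal of $\mathcal B$. Suppose that $a$ and $b$ generate the same ideal over each member of a family of local homomorphisms from $\mathcal B$ to complete local rings, whose kernels have zero intersection. Then $(a)=(b)$.
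\end{lemma}
\begin{proof}
For a suitable basis of $\Gamma$, both elements are units times distinguished polynomials in the first variable. By uniqueness in the preparation theorem, these polynomials agree under every homomorphism of the family. So they are equal.
\end{proof}

For an ordinary newform $f$ of weight two, consider the condition
\begin{equation}\label{star}
\text{$\cF^\Sigma_{f,\xi}$ and $\cL^\Sigma_{f,\xi}$ generate the same non-zero ideal of $\bar{\mathbb F}_p[[\Gamma]]$.}
\end{equation}
It is independent of $\Sigma$. By (\ref{poly}) and Corollary \ref{congL}, it depends only on $\bar\rho_f$ and on the reduction of $\xi$.

\begin{proposition}\label{wt2}
If (\ref{star}) holds, then $(\cF^\Sigma_{f,\xi})=(\cL^\Sigma_{f,\xi})$.
\end{proposition}
\begin{proof}
Suppose that $f$ does not have complex multiplication. By Proposition \ref{div} the quotient $\cL^\Sigma_{f,\xi}/\cF^\Sigma_{f,\xi}$ lies in $R^\ur$. By (\ref{star}) it is a unit.

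In general we approximate $f$ by raising the level, as in \cite{Ta}. Let $M$ be the level of the ordinary stabilization of $f$. Given $n$, choose a prime $q\notin\Sigma$ whose Frobenius is close to complex conjugation, so that $a_q(f)\equiv q+1\equiv0\bmod p^n$. Let $Y$ and $Y'$ be the ordinary parts of $H^1(-,\cO)$ for the modular curves of levels $\Gamma_1(M)$ and $\Gamma_1(M)\cap\Gamma_0(q)$.

By Ihara's lemma \cite[Theorem 4.1]{Ri84}, the degeneracy map $Y^2\to Y'$ has torsion-free cokernel, and its transpose $Y'\to Y^2$ is onto. The entries of the composite lie in the ideal $(q+1,T_q)$. So $Y'/Y^2$ surjects onto $(Y_f/p^n)^2$, where $Y_f$ is the maximal torsion-free $f$-isotypic quotient of $Y$. Thus the eigenvalues of $f$ define a homomorphism $\mathbb T\to\cO/p^n$. Here $\mathbb T$ is a local component of the reduced Hecke algebra, away from $\Sigma\cup\{q\}$, of the ordinary $q$-new forms.

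These forms are Steinberg at $q$, so they do not have complex multiplication, and they satisfy (\ref{star}). By (\ref{poly}) and Proposition \ref{measure}, their functions $\cF^{\Sigma\cup\{q\}}$ and $\cL^{\Sigma\cup\{q\}}$ come from two elements of $\mathbb T^\ur[[\Gamma]]$, which reduce modulo $p^n$ to those of $f$. By the first case and Lemma \ref{weier}, these two elements generate the same ideal. The Euler factor at $q$ is not a zero divisor in $R^\ur/p^n$, so it can be cancelled. Hence $\cF^\Sigma_{f,\xi}$ and $\cL^\Sigma_{f,\xi}$ generate the same ideal modulo $p^n$ for every $n$.
\end{proof}

\begin{proposition}\label{red}
If $\bar\rho_f|_{G_K}$ is reducible over $\bar{\mathbb F}_p$, then (\ref{star}) holds for every $\xi$.
\end{proposition}
\begin{proof}
Either $\bar\rho_f$ is a sum of two characters, or it is induced from a character of $G_K$. In the first case, Teichm\"uller lifts give an Eisenstein series of weight two with residual representation $\bar\rho_f$. We let $f'$ be the holomorphic form obtained from it by deleting the terms of index not prime to $\Sigma$. In the second case, lift the character to a Hecke character of type $(1,0)$ unramified outside $\Sigma$, and let $f'$ be its theta series.

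In both cases $V_{f'}|_{G_K}=\phi_1\oplus\phi_2$. For generic $\eta$, the characters $\phi_1\eta$ and $\phi_2\eta$ have types $(0,-k)$ and $(1,1-k)$ in the first case, and $(1,-k)$ and $(0,1-k)$ in the second. Comparing (\ref{interp}) with (\ref{katz}) gives
$$\cL^\Sigma_{f',\xi}=\sqrt{-D}\cdot\mathscr K^\Sigma(\phi_1\xi\Psi)\,\mathscr K^\Sigma(\phi_2\xi\Psi).$$
Let $\xi_i$ be the Teichm\"uller lift of the reduction of $\phi_i\xi$. By Corollary \ref{congL} and (\ref{poly}) we have, modulo $\varpi$ and up to units,
$$\cL^\Sigma_{f,\xi}\equiv\mathscr K^\Sigma(\xi_1\Psi)\,\mathscr K^\Sigma(\xi_2\Psi),\qquad\cF^\Sigma_{f,\xi}\equiv\cF^\Sigma(\xi_1)\,\cF^\Sigma(\xi_2).$$
Theorem \ref{rubin} now gives (\ref{star}).
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}]
Theorem \ref{T3}(i) follows from Proposition \ref{div} and Lemma \ref{char}.

Under the hypothesis of Theorem \ref{T1}, every weight two member of $\bff$ satisfies (\ref{star}), by Proposition \ref{red}. The same is true in Theorem \ref{T3}(ii), because (\ref{star}) depends only on the residual data. So $\cF^\Sigma_{\bff,\xi}$ and $\cL^\Sigma_{\bff,\xi}$ are non-zero modulo the maximal ideal of $\I^\ur$. By Proposition \ref{wt2} they generate the same ideal at every point of weight two. These points are Zariski dense, and Lemma \ref{weier} gives
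$$(\cF^\Sigma_{\bff,\xi})=(\cL^\Sigma_{\bff,\xi}).$$
By (\ref{poly}) this equality specializes to every point of $\I$. Lemma \ref{char}, applied over $\I$ and over $\cO$, turns it into the stated equalities for $X^\Sigma$ and for $X$.
\end{proof}

\begin{remark}
The equality also specializes at every character. Let $f$ be a weight two form as in Theorem \ref{T2}, and let $\eta$ be generic. Let $A_\eta$ be the quotient of $(V_f\otimes\eta)^*(1)$ by a stable lattice. By Lemma \ref{matrix}, the kernel of $H^1(G_{K,\Sigma},A_\eta)\to H^1(K_\pb,A_\eta)$ has length
$$\operatorname{ord}_\varpi\cL^\Sigma(f,\eta)+\operatorname{length}H^0(K,A_\eta)-\operatorname{length}H^0(K_\pb,A_\eta).$$
This expresses the order of a Selmer group exactly in terms of the complex $L$-value (\ref{interp}).
\end{remark}

\end{document}
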